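\documentclass[a4paper]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dBL}{d_{\mathrm{BL}}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}

\title{Failure of the hydrodynamic limit for interacting Brownian particles in dimension two and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
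\maketitle

\begin{abstract}
In 1991 Varadhan proved that Brownian particles on a circle with a short-range repulsion follow a nonlinear diffusion equation whenever their initial entropy is of the order of the number of particles. We show that this theorem does not extend to any dimension $d\geq2$. There are smooth, non-negative, compactly supported potentials, which may be chosen either repulsive or radial, for which a non-equilibrium density profile does not move at all on the diffusive time scale. This happens even at arbitrarily low density. For a potential that is both radial and repulsive, and singular at the origin, we obtain the same conclusion from well-prepared initial data. In both cases a vanishing fraction of the particles forms impermeable walls which carry a macroscopic stress. The large deviation bound predicted by macroscopic fluctuation theory fails as well.
\end{abstract}

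\section{Introduction}
\subsection{Motivation of the study and state of the art}
Consider $N$ particles on the torus $\T_L^d=(\R/L\Z)^d$ which move according to
\[
dX_i=-\sum_{j\neq i}\nabla V(X_i-X_j)\,dt+\sqrt2\,dB_i,\qquad i=1,\dots,N. \tag{P}
\]
Here $V$ is a fixed even potential of finite range and $N$ is of order $L^d$. The process is ergodic and reversible for its Gibbs measure $\pi_L$. As $L\to\infty$, the empirical measure
\[
\mu^L_t=L^{-d}\sum_{i=1}^N\delta_{X_i(L^2t)/L}
\]
is expected to converge to a solution of
\begin{equation}\label{hydro}
\partial_t\rho=\Delta P(\rho),
\end{equation}
where $P$ is the thermodynamic pressure, see \cite[Part II]{Spohn91}. Such a statement has two standard forms. In the form of Guo, Papanicolaou and Varadhan \cite{GPV}, one assumes that $\mu_0^L$ converges and that the initial entropy relative to $\pi_L$ is $O(N)$. In the weaker form, which goes back to Yau \cite{Yau}, the data are \textit{well prepared}: up to $o(N)$, they have the entropy of a local equilibrium state.

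In dimension one, Rost \cite{Rost} treated hard rods, and the corresponding large deviations are obtained in \cite{GNP}. Varadhan \cite{Varadhan} proved the first form for every even, compactly supported $C^1$ potential such that
\begin{equation}\label{repulsive}
V\geq0,\qquad V(0)>0,\qquad x\cdot\nabla V(x)\leq0.
\end{equation}
We call such potentials \textit{repulsive}. See \cite{OV} for particles with inertia.

In higher dimensions, equilibrium fluctuations are studied in \cite{Spohn86}, and moderate interactions, for which the range grows with $N$, in \cite{Oel}. The closest work to ours is that of Uchiyama \cite{Uchiyama}. He identified the averaged virial with the pressure and reduced the derivation of \eqref{hydro} to an a priori moment bound, which rules out concentration of the virial. We refer to \cite{FLR} for a review. As far as we know, it has remained open whether Varadhan's theorem holds for $d\geq2$ without such an additional hypothesis.

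We answer this question in the negative, in every dimension $d\geq2$. Clusters of about $\sqrt L$ particles are placed at the lattice points of finitely many hyperplanes. They contain only $O(L^{d-1/2})$ particles and cost an energy $O(L^d)$. However, a bond between two clusters can transmit a force of order $L$, which is what a membrane of size $L$ needs in order to resist a pressure difference of order one. The main difficulty is that entropy controls only averages, whereas we must show that not a single bond breaks. We do this by combining an $L^1$-estimate for the force exerted by the remaining particles with a sharp gradient bound for a Green function. A second construction, in which concave arches replace the membranes, disproves even the well-prepared form for a radial repulsive potential with a singularity.

Several ingredients are borrowed. Clustering for bounded potentials is known in physics \cite{Likos}. Conditioning a Gibbs measure on a set and estimating a Dirichlet form is a standard approach to metastability \cite{BdH}. Concave arches occur in the sparse jammed packings of \cite{Bor,Kahle,DC}, and Lemma \ref{rigid} is a first-order rigidity argument of the kind studied in \cite{RW}.

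\subsection{Notations and assumptions}\label{assumptions}
Throughout, $d\geq2$ and $\T^d=\T_1^d$. We put $H(x)=\sum_{i<j}V(x_i-x_j)$, so that $\pi_L$ has density proportional to $e^{-H}$ on $(\T_L^d)^N$. The bounded Lipschitz distance between finite measures is denoted by $\dBL$. If $\mu$ is a measure or a density on $\T^d$, then $\bar\mu$ is its marginal on $\T^2$, corresponding to the first two coordinates. Thus $\bar\mu=\mu$ when $d=2$.

Our first theorem concerns even potentials $V\in C_c^\infty(\R^d)$ for which there exist $R\geq d+2$, $r_0>0$, $\kappa>0$ and $\tau\in\R$ with the following properties.
\begin{itemize}
\item[$(A1)$] Positivity and range: $V(x)>0$ for $|x|<R$ and $V(x)=0$ for $|x|\geq R$. On $\{|x|\geq R-r_0\}$, $V$ is a non-increasing function of $|x|$.
\item[$(A2)$] Behavior near the lattice: for $z\in\Z^d$ and $|y|\leq r_0$,
\[
V(z+y)=\begin{cases}V(z)+\tau\, z\cdot y+\frac\kappa2|y|^2,&|z|=1,\\ V(z),&|z|\neq1.\end{cases}
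\]
\end{itemize}
Such potentials are superstable. The assumptions are preserved when $V$ is multiplied by a positive constant, so they put no restriction on the temperature.

\begin{remark}\label{examples}
Choose $R\geq d+2$ with $R^2\in\Z+\frac12$, and $\eps>0$ such that $[R-2\eps,R+\eps]$ contains no $|z|$ with $z\in\Z^d$. Below, $v$ is smooth, positive on $[0,R)$, non-increasing on $[R-\eps,R]$ and zero beyond $R$.
\begin{itemize}
\item[$i.)$] A radial example is $V(x)=v(|x|)$, where $v(s)=(1+s^2)/2$ near $s=1$ and $v=1$ on $[0,0.9]\cup[1.1,R-\eps]$. Here $\tau=\kappa=1$.
\item[$ii.)$] For a repulsive example, let $v$ be non-increasing, equal to $2$ on $[0,0.9]$ and to $1$ on $[1.1,R-\eps]$, with $\tau=v'(1)<0$. Around each $z\in\Z^d$ with $|z|=1$, add to $v(|z+y|)$ the function
\[
\chi(y/\eps')\Big(v(1)+\tau\,z\cdot y+\tfrac12|y|^2-v(|z+y|)\Big),
\]
where $\chi$ is a radial cutoff equal to $1$ near $0$. This function has gradient $O(\eps')$. Hence \eqref{repulsive}, $(A1)$ and $(A2)$ hold for small $\eps'$.
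\item[$iii.)$] Let $V_0\in C_c^\infty(\R^d)$ be even, non-negative and constant near $0$, and let $V$ be one of the two examples. If $a$ exceeds twice the range of $V_0$, then for every $\lambda>0$ the potential $V_0+\lambda V(\cdot/a)$ satisfies $(A1)$ and $(A2)$ when $a$ is taken as the unit of length.
\end{itemize}
\end{remark}

\subsection{Outline}
Section \ref{s2} states the results. Theorem \ref{main} is proved in Sections \ref{s3} to \ref{s5}: we construct a set of configurations with walls, show that the Gibbs measure conditioned on this set stays away from its boundary, and draw the consequences for the dynamics. Section \ref{s6} treats the radial repulsive potential of Theorem \ref{second}. The Green function estimate is proved in the Appendix (Section \ref{app}).

\section{Main results}\label{s2}
\subsection{Complements of statistical mechanics}
Let $V\geq0$ have finite range and be smooth outside the origin. Put $Z(\Lambda,n)=\frac1{n!}\int_{\Lambda^n}e^{-H}$. For cubes with $|\Lambda|\to\infty$ and $n/|\Lambda|\to\rho$, the free energy
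\[
F(\rho)=-\lim|\Lambda|^{-1}\log Z(\Lambda,n)
\]
exists and is finite, convex and continuous on $[0,\infty)$. Tori give the same limit. The pressure $P(\rho)=\rho F'(\rho)-F(\rho)$ is continuous and non-decreasing, and it is strictly increasing near $0$. For these facts see \cite[Chapters 3 and 4]{Ruelle}.

The solution of (P) is the diffusion associated with the Dirichlet form $\int|\nabla\psi|^2d\pi_L$. This remains true when $V$ is singular at $0$, since collisions have zero capacity for $d\geq2$. The forward-backward martingale decomposition of Lyons and Zheng (\cite{LZ}, \cite[Section 5.7]{FOT}) and Doob's inequality give, for Lipschitz functions $\psi$,
\begin{equation}\label{LZ}
\E_{\pi_L}\sup_{s\leq t}|\psi(X(s))-\psi(X(0))|^2\leq C_0\,t\int|\nabla\psi|^2\,d\pi_L
\end{equation}
with an absolute constant $C_0$.

\subsection{Definitions and main theorems}
\begin{definition}
A frozen sequence with profile $\rho\in L^\infty(\T^d)$ consists of a sequence of sizes $L\to\infty$, particle numbers $N_L$ and permutation invariant initial laws $f_L\,d\pi_L$ such that, for every $T>0$,
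\[
\sup_{t\leq T}\dBL(\mu_t^L,\rho)\to0\quad\text{in probability.}
\]
\end{definition}
The entropy of $f_L\,d\pi_L$ relative to $\pi_L$ is at most $\log\|f_L\|_\infty$, and we shall bound this larger quantity.

\begin{theorem}[Smooth potentials]\label{main}
Let $V$ satisfy $(A1)$ and $(A2)$. Let $\rho_0\in C(\T^2)$ be non-negative and not identically zero, and let $\delta>0$. Then there is a frozen sequence with a profile $\rho$ such that
\[
\dBL(\bar\rho,\rho_0)\leq\delta\qquad\text{and}\qquad \sup_L L^{-d}\log\|f_L\|_\infty<\infty.
\]
\end{theorem}

\begin{theorem}[Well-prepared data]\label{second}
There is a radial, non-increasing potential $V\in C^\infty(\R^d\setminus\{0\})$, supported in the unit ball, with the following property. For every $\rho_0$ as above there is a frozen sequence with a profile $\rho$ such that $\bar\rho=\rho_0$ and
\begin{equation}\label{prepared}
\limsup_L L^{-d}\log\|f_L\|_\infty\leq\int_{\T^d}F(\rho)-F\Big(\int_{\T^d}\rho\Big).
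\end{equation}
\end{theorem}
The right-hand side of \eqref{prepared} is the entropy per unit volume of a local equilibrium state with profile $\rho$.

\begin{corollary}\label{failure}
Assume that $P\circ\rho_0$ is not constant and, in Theorem \ref{main}, that $\delta$ is small enough. Then in both theorems the limit of $\mu^L$ is not a distributional solution of \eqref{hydro}. Moreover, there is $C<\infty$ such that, along the sequence and for all $T,\eps>0$,
\begin{equation}\label{ld}
\liminf_L L^{-d}\log\PP_{\pi_L}\Big(\sup_{t\leq T}\dBL(\mu^L_t,\rho)\leq\eps\Big)\geq-C.
\end{equation}
\end{corollary}
\begin{proof}
A time-independent $\rho$ solves \eqref{hydro} only if $P(\rho)$ is constant. In that case $\rho$ takes its values in an interval on which $P$ is constant, and so $P(\bar\rho)=P(\int\rho)$ a.e. This settles the first claim for Theorem \ref{second}. Suppose that it happens in Theorem \ref{main} along a sequence $\delta\to0$, and put $m=\int\rho_0$. For each $\eps>0$ the marginals $\bar\rho$ eventually take their values in the closed interval $\{|P-P(m)|\leq\eps\}$. So does their weak limit $\rho_0$, a contradiction. Finally, the probability in \eqref{ld} is at least $(1-o(1))/\|f_L\|_\infty$.
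\end{proof}

\begin{remark}
Every non-constant $\rho_0$ of sufficiently low density is covered by Corollary \ref{failure}. Macroscopic fluctuation theory \cite{MFT} assigns to the constant path $\rho$ the dynamical cost
\[
T\,\sup_{\varphi\in C^\infty(\T^d)}\int\big(-P(\rho)\Delta\varphi-\rho|\nabla\varphi|^2\big).
\]
The supremum is positive, so this prediction is incompatible with \eqref{ld} for large $T$.
\end{remark}

\begin{remark}
The initial laws above are specially constructed, and we make no claim about exact local Gibbs laws. The potential of Theorem \ref{second} is very irregular near the origin. Our results do not decide the problem for radial repulsive potentials that are smooth or of power type, nor for hard spheres.
\end{remark}

\section{Construction of the walls and first estimates}\label{s3}
In Sections \ref{s3} and \ref{s4}, $V$ satisfies $(A1)$ and $(A2)$. We fix a large integer $K$ and a small $r>0$, and let $L=Kn$ with $n$ even. We put
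\[
M=\lceil A\sqrt L\,\rceil,
\]
where $A\geq1$ will be chosen in Lemma \ref{bonds}. The constants $c,C$ may depend on $d,V,\rho_0,K,r$, but not on $A$ or $L$, and $C_d$ depends only on $d$. All statements are for sufficiently large $L$. Let
\[
G=\{z\in(\Z/L\Z)^2:\ z_1\in n\Z\text{ or }z_2\in n\Z\},\qquad\Gamma=G\times(\Z/L\Z)^{d-2}.
\]
We write $z\sim z'$ if $|z-z'|=1$. Then $|\Gamma|\leq2KL^{d-1}$, and every edge of $\Gamma$ belongs to a closed coordinate line contained in $\Gamma$. The graph distance on $\Gamma$ is at most three times the $\ell^1$ distance. The hyperplanes $\{y_1\in n\Z\}$ and $\{y_2\in n\Z\}$ cut $\T_L^d$ into $K^2$ open \textit{cells} $Q$.

There are $M|\Gamma|$ \textit{wall particles}, at the positions $z+u_{z,i}$ with $z\in\Gamma$, $1\leq i\leq M$ and $u_{z,i}\in\R^d$. We require $u$ to lie in the convex set
\[
\cU=\{D(u)<r\},\qquad D(u)=\max\{|u_{z,i}-u_{z',i'}|:\ z=z'\text{ or }z\sim z'\}.
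\]
For $u\in\cU$ we have
\begin{equation}\label{lip}
|u_{z,i}-u_{z',i'}|\leq C_dr|z-z'|\qquad(z\neq z').
\end{equation}
We extend the displacement to $\T_L^d$, coordinate by coordinate, by setting
\[
\tilde u^k(y)=\min_{z\in\Gamma}\big(u^k_{z,1}+C_dr|y-z|\big).
\]
This operation commutes with adding a constant, and $\|\tilde u-\tilde u'\|_\infty\leq\sqrt d\,\|u-u'\|_\infty$. For small $r$ the function $\tilde u$ is $\frac12$-Lipschitz. Hence $\Phi_u(y)=y+\tilde u(y)$ is a homeomorphism of $\T_L^d$ which changes distances by a factor between $\frac12$ and $\frac32$.

The remaining $N_f$ particles are called \textit{fluid particles}. We assign
\[
N_Q=\Big\lfloor\int_Q\rho_0(y_1/L,y_2/L)\,dy\Big\rfloor
\]
of them to the cell $Q$, and write $Q(j)$ for the cell of particle $j$. Wall and fluid particles obey the same equation (P). The names refer only to their positions.

\begin{definition}
The trap $\cT$ is the set of configurations such that $u\in\cU$ and $x_j\in\Phi_u(Q(j))$ for every fluid particle $j$. We put $\nu=\pi_L(\,\cdot\,|\,\cT)$.
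\end{definition}
The trap is open and translation invariant. A configuration in $\cT$ determines $u$ up to a constant in $L\Z^d$.

\begin{lemma}\label{energy}
On $\cU$, the interaction energy among the wall particles equals a constant plus
\[
S(u)=\frac{\kappa M^2}2\sum_{z\sim z'}|\bar u_z-\bar u_{z'}|^2+\frac{\kappa M}2\sum_z\deg(z)\sum_i|u_{z,i}-\bar u_z|^2,
\]
where $\bar u_z=M^{-1}\sum_iu_{z,i}$ and each edge is counted once.
\end{lemma}
\begin{proof}
We use \eqref{lip} with $r$ small. Clusters with $|z-z'|>2R$ do not interact. For all other pairs the relative displacement is at most $r_0$, so $(A2)$ applies. An edge $z'=z+e_k$ contributes the linear term $\tau M^2e_k\cdot(\bar u_{z'}-\bar u_z)$, and these terms cancel along each closed line. The quadratic terms add up to $\frac\kappa2\sum_{z\sim z'}\sum_{i,i'}|u_{z,i}-u_{z',i'}|^2=S(u)$.
\end{proof}

The walls act on a fluid particle through the potential
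\[
U^u=\sum_zU^u_z,\qquad U_z^u(x)=\sum_iV(x-z-u_{z,i}).
\]
If $\dist(y,\partial Q)\leq1$, some $z\in\Gamma$ satisfies $|y-z|\leq1+\sqrt d/2$. All particles of this cluster are then within distance $d+1$ of $\Phi_u(y)$. By $(A1)$,
\begin{equation}\label{barrier}
U^u(\Phi_u(y))\geq cM\qquad\text{if }\dist(y,\partial Q)\leq1.
\end{equation}
We write $\omega_Q^u=\mathbf 1_{\Phi_u(Q)}e^{-U^u}$ and define $W$ on $\cU$ by
\[
e^{-W(u)}=\int\prod_{j}\omega^u_{Q(j)}(x_j)\prod_{j<j'}e^{-V(x_j-x_{j'})}\,dx,
\]
where only the fluid particles appear. Both $S$ and $W$ are unchanged when a constant is added to $u$. Under $\nu$, the law of $u$ modulo constants has density proportional to $\mathbf 1_\cU e^{-S-W}$.

\begin{lemma}\label{insertion}
For $u\in\cU$, every cell $Q$ and any family of at most $N_f$ points $x_j\in\T^d_L$,
\[
\int\omega_Q^u(x)\,e^{-\sum_jV(x-x_j)}\,dx\geq c|Q|.
\]
Consequently, under $\nu$ the conditional density of the fluid particle $j$, given all other particles, is at most $C\omega^u_{Q(j)}/|Q|$.
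\end{lemma}
\begin{proof}
The set $E=\Phi_u(\{y\in Q:\dist(y,\partial Q)>2R+2\})$ has volume at least $c|Q|$, and $U^u=0$ on $E$. By Jensen's inequality the integral is at least $|E|\exp(-N_f|E|^{-1}\int V)$. The second statement follows because $V\geq0$.
\end{proof}

\begin{lemma}\label{cost}
We have $\pi_L(\cT)\geq e^{-CA^2L^d}$.
\end{lemma}
\begin{proof}
Restrict all $u_{z,i}$ to the ball of radius $r/2$. This set has volume at least $c^{M|\Gamma|}$, and on it the energy among the wall particles is at most $CM^2|\Gamma|\leq CA^2L^d$. Repeated use of Lemma \ref{insertion} gives $e^{-W}\geq(cL^d)^{N_f}$. The normalizing constant of $\pi_L$ is at most $L^{d(N_f+M|\Gamma|)}$. Since $M|\Gamma|\log L=o(L^d)$, the claim follows.
\end{proof}

\section{$L^1$-estimates and stability of the walls}\label{s4}
Although a cluster creates a potential of size $M$, the mean force which the fluid exerts on it is bounded independently of $M$. We express this in the norm
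\[
\|v\|=\sum_{z\in\Gamma}\max_i|v_{z,i}|.
\]

\begin{lemma}\label{force}
For $u,u'\in\cU$ we have $|W(u)-W(u')|\leq C\|u-u'\|$.
\end{lemma}
\begin{proof}
We first show that
\begin{equation}\label{bv}
\int e^{-U_z^u(x)}\sum_i|\nabla V(x-z-u_{z,i})|\,dx\leq C.
\end{equation}
Take $z+u_{z,1}$ as the origin, so that the cluster lies in the ball of radius $r$. Where $|x|\leq R-2r$ we have $U_z^u\geq cM$, and the integrand is at most $CMe^{-cM}\leq C$. Where $|x|\geq R-2r$, each term is evaluated in the region where $V$ is radial and non-increasing. Therefore
\[
|\nabla V(x-z-u_{z,i})|\leq-2\,\partial_sV(x-z-u_{z,i}),
\]
where $\partial_s$ is the derivative in the direction $x/|x|$. The integrand is then at most $2\partial_se^{-U_z^u}$, and it vanishes for $|x|>R+r$. Integration along rays proves \eqref{bv}.

Since $\cU$ is convex, it suffices to prove the lemma when $\|u-u'\|_\infty$ is small. Differentiating along the segment from $u$ to $u'$ and using \eqref{bv}, we get
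\[
\|e^{-U^u}-e^{-U^{u'}}\|_{L^1}\leq\sum_z\|e^{-U_z^u}-e^{-U_z^{u'}}\|_{L^1}\leq C\|u-u'\|.
\]
A point in the symmetric difference of $\Phi_u(Q)$ and $\Phi_{u'}(Q)$ has the form $\Phi_u(y)$ with $\dist(y,\partial Q)\leq C\|u-u'\|_\infty$. By \eqref{barrier}, the integral of $e^{-U^u}$ over this set is at most $CL^{d-1}e^{-cM}\|u-u'\|_\infty$. Hence
\[
\|\omega_Q^u-\omega_Q^{u'}\|_{L^1}\leq C\|u-u'\|.
\]
Now replace the factors $\omega^u_{Q(j)}$ in the definition of $W$ by $\omega^{u'}_{Q(j)}$, one at a time. For fixed positions of the other particles, the integral in $x_j$ is at least $c|Q|$ by Lemma \ref{insertion}, and it changes by at most $C\|u-u'\|$. Each replacement therefore multiplies the full integral by at most $1+CL^{-d}\|u-u'\|$. There are $N_f\leq CL^d$ replacements, and the roles of $u$ and $u'$ can be exchanged.
\end{proof}

\begin{lemma}\label{bonds}
If $A$ is large enough, then $\nu(D(u)>r/2)\leq e^{-cM}$.
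\end{lemma}
\begin{proof}
Extend $W$ to all $u$ by
\[
\widetilde W(u)=\inf_{u'\in\cU}\big(W(u')+C\|u-u'\|\big),
\]
with the constant of Lemma \ref{force}. This extension has the same Lipschitz constant and is invariant under adding constants. Let $\tilde\nu$ be the probability measure with density proportional to $e^{-S-\widetilde W}$ on the space of all $u$ modulo constants. The law of $u$ under $\nu$ is $\tilde\nu(\,\cdot\,|\,\cU)$, so it is enough to prove the estimate for $\tilde\nu$.

Let $\ell(u)=u^k_{z,i}-u^k_{z',i'}$ be one coordinate of one of the differences occurring in $D$. Write $S(u)=\frac12B(u,u)$ with $B$ symmetric and bilinear, and let $v$ solve $B(v,\cdot)=\ell$. The change of variables $u\mapsto u+tv$ gives
\begin{equation}\label{laplace}
\int e^{t\ell}\,d\tilde\nu\leq\exp\Big(\frac{t^2}2\ell(v)+C|t|\,\|v\|\Big),\qquad t\in\R.
\end{equation}
We read off $v$ from Lemma \ref{energy}. Only its $k$-th coordinate is non-zero. Its cluster averages are $g/(\kappa M^2)$, where $g$ has zero mean and
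\[
-\Delta_\Gamma g=\delta_z-\delta_{z'}.
\]
Its deviations from these averages are bounded by $C/M$ and vanish outside the clusters $z$ and $z'$. The number $g(z)-g(z')$ is the effective resistance between $z$ and $z'$, so it is at most $1$. Lemma \ref{green} gives $\|g\|_{\ell^1}\leq CL$. Thus
\[
\ell(v)\leq\frac CM,\qquad\|v\|\leq C\Big(\frac L{M^2}+\frac1M\Big)\leq C\Big(\frac1{A^2}+\frac1M\Big).
\]
Choose $A$ so large that $C\|v\|\leq r/(4\sqrt d)$ in \eqref{laplace}. Markov's inequality with $t=\pm cM$ yields
\[
\tilde\nu\big(|\ell|>r/(2\sqrt d)\big)\leq2e^{-cM}.
\]
There are at most $CM^2|\Gamma|$ functionals $\ell$, and a union bound completes the proof.
\end{proof}

From now on $A$ is fixed.

\begin{corollary}\label{cutoff}
There is a Lipschitz function $\theta$ with values in $[0,1]$, vanishing outside $\cT$, such that
\begin{equation}\label{small}
\nu(\theta<1)+\int|\nabla\theta|^2\,d\nu\leq\exp(-L^{1/5}).
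\end{equation}
\end{corollary}
\begin{proof}
On $\cT$ we set
\[
\theta=\min\Big\{1,\ 2-\frac{2D(u)}r,\ \min_j\dist\big(\Phi_u^{-1}(x_j),\partial Q(j)\big)\Big\}.
\]
This function vanishes on $\partial\cT$, and its extension by zero has Lipschitz constant at most $C$. By Lemma \ref{bonds}, Lemma \ref{insertion} and \eqref{barrier}, we have $\nu(\theta<1)\leq CL^de^{-cM}$. Moreover, $\nabla\theta=0$ a.e.\ on $\{\theta=1\}$.
\end{proof}

\section{Properties of the dynamics}\label{s5}
The next two lemmas use only \eqref{small}, the conditional density bound of Lemma \ref{insertion}, and the fact that there are $o(L^d)$ wall particles. They will be applied again in Section \ref{s6}.

\begin{lemma}\label{still}
For $\varphi\in C^\infty(\T^d)$ and $T>0$,
\[
\E_\nu\sup_{t\leq T}|\langle\mu_t^L-\mu_0^L,\varphi\rangle|^2\leq C_{\varphi,T}L^{-d}.
\]
\end{lemma}
\begin{proof}
The function $\psi(x)=L^{-d}\sum_i\varphi(x_i/L)$ satisfies $|\psi|\leq C_\varphi$ and $|\nabla\psi|^2\leq C_\varphi L^{-d-2}$. If $\theta(X(0))=1$, then
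\[
|\psi(X(s))-\psi(X(0))|\leq|(\theta\psi)(X(s))-(\theta\psi)(X(0))|+C_\varphi|\theta(X(s))-\theta(X(0))|.
\]
We apply \eqref{LZ} to $\theta\psi$ and to $\theta$, and divide by $\pi_L(\cT)$. Both gradients vanish a.e.\ outside $\cT$, so the right-hand sides become integrals with respect to $\nu$. The expectation in the lemma is therefore at most
\[
C_\varphi\,\nu(\theta<1)+C_\varphi TL^2\Big(L^{-d-2}+\int|\nabla\theta|^2\,d\nu\Big),
\]
and \eqref{small} gives the result.
\end{proof}

\begin{lemma}\label{select}
Let $E_L\subset\cT$ satisfy $\nu(E_L)\geq L^{-1/2}$. Along a subsequence, the laws of $\mu_0^L$ under $\nu(\,\cdot\,|\,E_L)$ converge. Every $\rho$ in the support of the limit law is the profile of a frozen sequence. Its initial laws are the symmetrizations of measures $\nu(\,\cdot\,|\,E_L')$ with $\nu(E_L')\geq L^{-1}$.
\end{lemma}
\begin{proof}
The total masses are bounded, so a convergent subsequence exists. Let $O\subset\T^d$ be open. Given the walls, the conditional density bound shows that the number of fluid particles in $LO$ is stochastically dominated by a sum of independent Bernoulli variables with total mean at most $CL^d|O|$. The wall particles carry no mass in the limit. Hence the limit law is carried by the closed set of densities bounded by $C$.

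Let $\rho$ be in its support. For each $\eps>0$,
\[
\liminf_L\nu\big(\dBL(\mu_0^L,\rho)<\eps\ \big|\ E_L\big)>0.
\]
We can thus choose $\eps_L\to0$ so slowly that $E_L'=E_L\cap\{\dBL(\mu_0^L,\rho)<\eps_L\}$ satisfies $\nu(E'_L)\geq L^{-1}$. Under $\nu(\,\cdot\,|\,E'_L)$, the expectation in Lemma \ref{still} is at most $C_{\varphi,T}L^{1-d}$, which tends to zero. Up to any prescribed error, $\dBL$ is controlled by finitely many smooth test functions, so $\sup_{t\leq T}\dBL(\mu^L_t,\rho)\to0$ in probability. Symmetrization does not change the law of $\mu^L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $E_L$ be the event that the wall particle $(0,1)$ lies within distance $rL$ of the origin. By translation invariance, $\nu(E_L)\geq c$. On $E_L$ we have $|\tilde u|\leq C_drL$, so every fluid particle is within distance $C_drL$ of its cell. Therefore
\[
\dBL(\bar\mu_0^L,\rho_0)\leq C_d\|\rho_0\|_\infty(K^{-1}+r)+o(1).
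\]
This is less than $\delta$ if $K$ was chosen large and $r$ small. Lemma \ref{select} provides a frozen sequence with $f_L\leq L/\pi_L(\cT)$, and Lemma \ref{cost} gives the required bound on $f_L$.
\end{proof}

\begin{remark}
The walls contribute an amount of order $L^{p/2-1}$ to the spatial average of the $p$-th power of the local particle number. They are therefore compatible with the second moment bound that comes from the energy, and they violate every moment bound with $p>2$.
\end{remark}

\section{The case of a radial repulsive potential}\label{s6}
We now prove Theorem \ref{second}. A radial repulsion can only push particles apart, so the walls must be held together by concave surfaces under compression. The potential will be $V=\sum_{k\geq1}V_k$, where $V_k$ acts at a small length scale $a_k$ and supports walls on a torus of size $L_k$.

Fix $R\geq d+2$ with $100R^2\in\Z+\frac12$, and put $a_k=(4R)^{-k}$. Suppose that $V_1,\dots,V_{k-1}$ have been defined. Let $a=a_k$, $K=k+1$ and $L=L_k=aKn$, where $n$ is a multiple of $9$. We take $n$ so large that $K$, $1/a$ and the $C^1$ norm of $V_1+\dots+V_{k-1}$ are at most $\log L$. The notation $O_*(s)$ stands for a quantity bounded in absolute value by $L^{C_d}s$. With $p=p(d)$ sufficiently large, we put
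\[
\beta=L^{-p},\qquad\eps=\beta^{9/4},\qquad\sigma=\beta^{7/2},\qquad\eta=\frac{\sigma}{10L^{d}},\qquad h=L^{1/4}.
\]

\subsection{A rigid frame with few distinct lengths}
We work in the torus of side $Kn$ and rescale by $a$ afterwards. Let $I=\{-3,\dots,4\}$. The planar nodes are
\begin{itemize}
\item the integer points with at least one coordinate in $I+n\Z$;
\item the points of $(\Z+\frac12)^2$ with at least one coordinate in $\frac12+n\Z$.
\end{itemize}
The unit squares centered at the points of the second kind form the \textit{core}. The set of nodes is the product of this planar set with $(q\Z/Kn\Z)^{d-2}$, where $q=9/10$. A copy of the planar set is called a \textit{sheet}. A \textit{strut} is a pair of nodes at distance less than $\sqrt2$. The squared length of a strut is one of
\[
\tfrac12,\quad1,\quad q^2,\quad q^2+\tfrac12,\quad q^2+1,\quad2q^2.
\]
All squared distances between nodes lie in $\frac1{100}\Z$, so no distance equals $R$.

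We now move each node $z$ slightly, to a position $p_z$, in the same way in every sheet. Put $m=n-7$ and $b=\lceil n^{2/3}\rceil$. For $0\leq j\leq m$, write $\gamma(j)=j(m-j)$ with three digits in base $b$. Let $\gamma_i(j)$ be the number formed by its last $i$ digits, so that $\gamma_0=0$ and $\gamma_3=\gamma$. Consider the \textit{span} formed by the nodes $(4+j,z_2)$ with $0\leq j\leq m$ and $z_2\in I$. For $i=1,2,3$:
\begin{itemize}
\item move the $j$-th nodes of the rows $z_2=1+i$ and $z_2=-i$ towards the core by $\beta\gamma_i(j)$;
\item move them along their row, keeping the two end nodes fixed, so that the $m$ struts of the row have a common length $\ell_i$.
\end{itemize}
We do the same in all other horizontal and vertical spans. The core and the crossings of the walls are not moved.

With $\Delta$ denoting the forward difference in $j$, the length $\ell_i$ is determined by
\[
\sum_j\big(\ell_i^2-\beta^2(\Delta\gamma_i(j))^2\big)^{1/2}=m.
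\]
Hence the displacements along the rows are $O_*(\beta^2)$, and
\[
\ell_i=1+\frac{\beta^2S_i}{2m}+O_*(\beta^4),\qquad S_i=\sum_j(\Delta\gamma_i(j))^2\in\Z.
\]
Up to $O_*(\beta^4)$, each strut in a sheet therefore has one of the lengths
\[
2^{-1/2},\qquad1+\frac{\beta^2S_i}{2m},\qquad1-\beta l\,b^{\,i-1}\qquad(1\leq i\leq3,\ 0\leq l<b).
\]
Let $\cL$ consist of these numbers $\ell$, the numbers $(q^2+\ell^2)^{1/2}$, and $q$ and $q\sqrt2$. Then $|\cL|\leq Cb$, and distinct elements of $\cL$ differ by at least $c\beta^2/n$, which is much larger than $\eps$. In the configuration $(p_z)$, each strut $e$ has length $\ell_e+O_*(\beta^4)$ for some $\ell_e\in\cL$. The digits serve only to keep $|\cL|$ small.

Given further displacements $u_z\in\R^d$, we write $\lambda_e(u)=|p_z+u_z-p_{z'}-u_{z'}|$ for the length of the strut $e=\{z,z'\}$.

\begin{lemma}\label{rigid}
Assume that $|u_z-u_{z'}|\leq\eps$ and $\lambda_e(u)\geq\ell_e-2\sigma$ for all struts $e=\{z,z'\}$. Then $|u_z-u_{z'}|\leq\eps/2$ for all struts.
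\end{lemma}
\begin{proof}
Let $\delta_e$ be the component of $u_z-u_{z'}$ in the direction of $p_z-p_{z'}$, and let $\delta_e^0$ be its component in the direction of $z-z'$. Since $\lambda_e(u)=\lambda_e(0)+\delta_e+O(\eps^2)$, we have
\begin{equation}\label{elong}
\delta_e\geq-3\sigma,\qquad\delta_e^0\geq-3\sigma-|O_*(\beta\eps)|.
\end{equation}
We write $s\approx s'$ if $s-s'=O_*(\beta^{5/2})$. It suffices to show that $u$ is constant in this sense. By \eqref{elong}, if a sum of terms $\delta_e^0$ is at most $O_*(\beta^{5/2})$, then each of its terms is $\approx0$. In particular, $\delta^0_e\approx0$ along every closed coordinate line of nodes.

\textit{Step 1: the struts across a wall.} Consider the top row of a horizontal wall in one sheet, and let $\alpha_e$ be the angle of its strut $e$ with the horizontal. Inside a span, $\tan\alpha_e=-\beta\Delta\gamma+O_*(\beta^3)$, and elsewhere $\alpha_e=0$. We sum $\delta_e/\cos\alpha_e$ around the closed row. The horizontal increments of $u$ cancel. Denoting by $w_j$ the vertical component of $u$ at the $j$-th node of a span, we obtain
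\[
\sum_{\text{spans}}\ \sum_{j=0}^{m-1}\Delta\gamma(j)\,\Delta w_j\leq O_*(\sigma/\beta)=O_*(\beta^{5/2}).
\]
The bottom row gives the same inequality with $-w$ in place of $w$. We add the two inequalities and sum by parts, using $\Delta\gamma(j)=m-2j-1$. With $t_j=w_j^{\mathrm{top}}-w_j^{\mathrm{bottom}}$, this gives
\[
\sum_{\text{spans}}\Big(2\sum_{j=1}^{m-1}t_j-(m-1)(t_0+t_m)\Big)\leq O_*(\beta^{5/2}).
\]
Now $t_j$ is the sum of the $\delta^0_e$ in the $j$-th column of the span. The two end columns belong to closed vertical lines, so $t_0\approx t_m\approx0$. Hence $\delta_e^0\approx0$ in all columns. The same argument applies to the vertical walls. Thus $\delta_e^0\approx0$ for all struts of original length $1$.

\textit{Step 2: a sheet.} In a core square, the sum of $\delta_e^0$ over the four struts at the center is $2^{-1/2}$ times the sum over the four sides. So these four terms are $\approx0$ too, and on the square $u$ agrees with an infinitesimal rigid motion. Adjacent squares share a side and the core is connected, so this motion is the same on the whole core. By periodicity it is a translation. Every other node is joined to the core by a horizontal and by a vertical chain of struts. Therefore $u^1$ and $u^2$ are constant on each sheet. This completes the proof if $d=2$.

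\textit{Step 3: the remaining directions.} Let $l\geq3$. We already know that $u^l$ is constant along the lines in direction $e_l$. Let $\{z,z'\}$ be a strut which either lies in a sheet or is parallel to some $e_{l'}$ with $3\leq l'\neq l$. Both diagonals of the rectangle with corners $z,z',z+qe_l,z'+qe_l$ are struts. Since $\delta^0_e\approx0$ on the four sides, the two diagonals have opposite values of $\delta_e^0$, and both must be $\approx0$. This means that
\[
(z'-z)\cdot(u_{z+qe_l}-u_z)+q\,(u^l_{z'}-u^l_z)\approx0.
\]
Summing over the translates of the rectangle in direction $e_l$ gives $u^l_{z'}\approx u^l_z$. Hence $u^l$ is constant. The first term is then $\approx0$, so $u^1$ and $u^2$ do not depend on the sheet.

We have shown that $u_z-u_{z'}=O_*(\beta^{5/2})$, which is less than $\eps/2$ if $p$ is large.
\end{proof}

\subsection{The potential and the trap}
Let $\chi$ be smooth and non-increasing, with $\chi=1$ on $(-\infty,-1]$ and $\chi=0$ on $[0,\infty)$. We define
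\[
V_k(x)=h\,\chi\Big(\frac{|x|/a-R}\eta\Big)+h\sum_{\ell\in\cL}\chi\Big(\frac{|x|/a-\ell+\sigma}\eta\Big).
\]
This function is smooth, radial and non-increasing, and it vanishes for $|x|\geq Ra_k$. Therefore $V=\sum_kV_k$ has the regularity and the support stated in Theorem \ref{second}. It does not depend on $\rho_0$.

On $\T_L^d$ with $L=L_k$, we place one wall particle at each point $a(p_z+u_z)$. Their number is $N_w\leq L^{d-1}(\log L)^{C_d}$. We put
\[
\cU=\big\{u:\ |u_z-u_{z'}|<\eps\ \text{ and }\ \lambda_e(u)>\ell_e-\sigma-2\eta\ \text{ for all struts }e=\{z,z'\}\big\}.
\]
The cells $Q$ and the numbers $N_Q$ are as in Section \ref{s3}, with side $L/K$. The trap $\cT$ is defined by $u\in\cU$ and $x_j\in Q(j)+au_0$. We define $\nu$, $U^u$, $\omega_Q^u$ and $W$ as before, with $\Phi_u(y)=y+au_0$. From now on, constants depend only on $d$, $V$ and $\rho_0$.

The terms $V_{k'}$ with $k'>k$ do not act between wall particles. On $\cU$, the distance of a pair can be near a step of $V_k$ only if the pair is a strut $e$ and the step is the one at $\ell_e-\sigma$. Hence the energy among the wall particles is
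\begin{equation}\label{steps}
\text{constant}+h\sum_e\chi\Big(\frac{\lambda_e(u)-\ell_e+\sigma}\eta\Big)+H_<(u),
\end{equation}
where $H_<$ comes from $V_1+\dots+V_{k-1}$ and has Lipschitz constant $O_*(1)$. Its total size is at most
\begin{equation}\label{wallcost}
N_w\big(Cbh+(\log L)^{C_d}\big)\leq L^{d-1/12}(\log L)^{C}.
\end{equation}
The first term of $V_k$ gives $U^u\geq h$ within distance $a$ of the boundaries of the translated cells.

Lemma \ref{insertion} remains true for configurations in $\cT$, with constants independent of $K$. To see this, let $E$ be the set of points of $Q+au_0$ at distance more than $2$ from its boundary and more than $s$ from the other particles. For a small $s$ depending only on $d$ and $\|\rho_0\|_\infty$, we have $|E|\geq|Q|/2$. On $E$ only the fluid particles of this cell act, and Jensen's inequality applies with $\int_{|x|>s}V<\infty$.

\begin{lemma}\label{cutoff2}
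The conclusion of Corollary \ref{cutoff} holds for this trap when $k$ is large.
\end{lemma}
\begin{proof}
Let $\cU_0$ be the subset of $\cU$ where $\lambda_e\geq\ell_e-\sigma$ for all $e$. Let $\cU_1$ be the subset where $\lambda_e\leq\ell_e-\sigma-\eta$ for some $e$. For $u\in\cU$, put
\[
u'_z=u_0+(1-L^{-d})(u_z-u_0).
\]
Then
\[
\lambda_e(u')\geq(1-L^{-d})\lambda_e(u)+L^{-d}\lambda_e(0)-CL^{-d}\eps^2\geq\ell_e-\sigma,
\]
so $u'\in\cU_0$. The map $u\mapsto u'$ is injective, and its Jacobian is at least $\frac12$ because $N_w=o(L^d)$. It leaves the cells unchanged.

Since $V$ is radial and monotone, $e^{-V}$ has finite total variation. Hence $\|\omega_Q^u-\omega_Q^{u'}\|_{L^1}=O_*(\eps)$, and the replacement argument in Lemma \ref{force} gives $W(u)-W(u')=O_*(\eps)$. The same bound holds for $H_<(u)-H_<(u')$. If $u\in\cU_1$, the middle term in \eqref{steps} is at least $h$ at $u$ and vanishes at $u'$. It follows that $\nu(u\in\cU_1)\leq4e^{-h}$.

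On $\cT$ we now set
\[
\theta=\min\Big\{1,\ \min_e\frac{\lambda_e(u)-\ell_e+\sigma+2\eta}\eta,\ \min_j\frac{\dist(x_j-au_0,\partial Q(j))}a\Big\}.
\]
By Lemma \ref{rigid}, equality in $|u_z-u_{z'}|\leq\eps$ never occurs on the closure of $\cU$. So $\theta$ vanishes on all of $\partial\cT$, and its extension by zero has a Lipschitz constant polynomial in $L$. The conditional density bound and the barrier $U^u\geq h$ give $\nu(\theta<1)\leq CL^de^{-h}$, and \eqref{small} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{second}]
Let $E_L$ be the event that $au_0$ lies within distance $L/\log L$ of the origin. Then $\nu(E_L)\geq c(\log L)^{-d}$. Since $K\to\infty$, we have $\bar\mu_0^L\to\rho_0$ uniformly on $E_L$. Lemmas \ref{cutoff2} and \ref{select} give a frozen sequence with $\bar\rho=\rho_0$.

It remains to prove \eqref{prepared}. Once the wall particles of a configuration have been labeled, the cells are determined. Hence at most $N^{N_w}\prod_QN_Q!$ labelings of a given configuration belong to $\cT$, and
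\[
f_L\leq\frac{L\,N^{N_w}\prod_QN_Q!}{N!\,\pi_L(\cT)}.
\]
To bound $\pi_L(\cT)$ from below, we require $|u_z|<\sigma/10$ for all $z$, and we confine the fluid particles to the sets $Q^-=\{y\in Q:\dist(y,\partial Q)>2\}$. There they interact neither with the walls nor with other cells. Using \eqref{wallcost} and $N_w\log L=o(L^d)$, we find
\[
f_L\leq e^{o(L^d)}\,\frac{Z(\T_L^d,N)}{\prod_QZ(Q^-,N_Q)}.
\]
Dividing $Q^-$ into large cubes separated by corridors of unit width gives, uniformly in $Q$,
\[
\log Z(Q^-,N_Q)\geq-|Q|\big(F(N_Q/|Q|)+o(1)\big).
\]
Consequently,
\[
\limsup_LL^{-d}\log\|f_L\|_\infty\leq\int_{\T^2}F(\rho_0)-F\Big(\int_{\T^2}\rho_0\Big).
\]
Since $\bar\rho=\rho_0$ and $F$ is convex, this implies \eqref{prepared}.
\end{proof}

\section{Appendix: The Green function of the wall graph}\label{app}
On a finite connected graph, let $p_t$ be the transition kernel of the random walk that crosses each edge at rate one. Put
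\[
\mathfrak d(z,z')=\int_0^\infty\|p_t(z,\cdot)-p_t(z',\cdot)\|_{\ell^1}\,dt.
\]
For any Markovian coupling $(Y,Y')$ of the walks started at $z$ and $z'$, and any stopping time $\zeta$, the strong Markov property gives
\begin{equation}\label{coupling}
\mathfrak d(z,z')\leq2\,\E\zeta+\E\,\mathfrak d(Y_\zeta,Y'_\zeta).
\end{equation}

\begin{lemma}\label{green}
Let $\Gamma$ be the graph of Section \ref{s3} and let $z\sim z'$. The mean-zero solution of $-\Delta_\Gamma g=\delta_z-\delta_{z'}$ satisfies $\|g\|_{\ell^1}\leq C_KL$.
\end{lemma}
\begin{proof}
We have $g=\int_0^\infty(p_t(z,\cdot)-p_t(z',\cdot))\,dt$, so it suffices to bound $\mathfrak d(z,z')$. The kernel is a product, and $z,z'$ differ in only one factor. We may therefore work in that factor. On the cycle $\Z/L\Z$, independent walks from adjacent points meet in mean time at most $L$, and \eqref{coupling} applies.

The graph $G$ consists of $K^2$ junctions joined by paths of length $n$. It has at most $2KL$ vertices, so its mean hitting times are at most $C_KL^2$. The mixing time of a reversible chain is bounded by a constant times its largest mean hitting time \cite[Chapter 4]{AF}. Hence
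\begin{equation}\label{worst}
\max\mathfrak d\leq C_KL^2.
\end{equation}

We next claim that
\begin{equation}\label{junction}
\mathfrak d(o,y)\leq C_KL\,s\qquad\text{if $o$ is a junction and $y$ is at distance $s$ from $o$.}
\end{equation}
By \eqref{worst} we may assume that $s<n/2$. Run the walks from $o$ and $y$ independently until their distances from $o$ agree, and afterwards let these distances move together. Stop when the distance of the second walk reaches $0$ or $n/2$. Up to this time it is a simple random walk started at $s$, and it dominates the distance of the first walk. Thus $\E\zeta\leq ns$, and with probability $1-2s/n$ both walks are at $o$ at time $\zeta$. Now \eqref{coupling} and \eqref{worst} give \eqref{junction}.

Finally, let $z\sim z'$ be at distances $s$ and $s+1\leq n/2$ from a junction $o$, on the same path. Couple the walks by reflection, so that they are at distances $s+1-J$ and $s+J$, starting from $J=1$. The process $J$ increases by one at rate one and, when $J\geq2$, decreases by one at rate one. When $J=1$, each walk jumps onto the other at rate one. Stop when the walks meet or when $J=s+1$. Comparison with a simple random walk absorbed at $0$ shows that $\E\zeta\leq s$, and that the second outcome has probability at most $1/(s+1)$. In that case one walk is at $o$ and the other is at distance $2s+1$ from it. By \eqref{coupling} and \eqref{junction},
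\[
\mathfrak d(z,z')\leq2s+C_KL\,\frac{2s+1}{s+1}\leq C_K'L.\qedhere
\]
\end{proof}

\end{document}
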